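\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathcal{E}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\lt}{\mathrm{left}}
\newcommand{\rt}{\mathrm{right}}

\begin{document}

\title{Server Span and Waiting Times of the Long Chain under FCFS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how closely the first come first served policy (FCFS) keeps together the servers of a long chain. For $J$ servers and constant service times, the server span is of order $\sqrt J$, up to a power of $\log J$. The best previous upper bound known to us is $O(J\log J)$. The model coincides with greedy two-choice allocation on a cycle, so this settles the growth exponent of the gap of that process, left open by Peres, Talwar and Wieder \cite{ptw}. We deduce that the mean waiting time at load $\rho$ is of order $(1-\rho)^{-1/3}+1/(J(1-\rho))$, again up to a power of $\log J$. The chain therefore performs like a pooled system only when $1-\rho$ is smaller than about $J^{-3/2}$.
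\end{abstract}

\section{Introduction}

In a parallel service system, each customer type can be handled by only some of the servers. The best known sparse design is the \emph{long chain} of Jordan and Graves \cite{jg}. It has servers $s_0,\ldots,s_{J-1}$ and customer types $c_0,\ldots,c_{J-1}$, and type $c_j$ is compatible with $s_j$ and $s_{j+1}$, with indices modulo $J$. We consider this system under FCFS: a server that becomes free takes the earliest waiting customer compatible with it.

The attraction of FCFS is \emph{resource pooling}. Without any central control, the servers advance through the queue together, as if they formed a single fast server. Stability under FCFS was studied by Foss and Chernova \cite{fc}, fluid models by Talreja and Whitt \cite{tw}, product forms for exponential service by Adan and Weiss \cite{aw12,aw14}, and heavy traffic for a fixed graph by Hillas, Caldentey and Gupta \cite{hcg}. For chains and other sparse designs under different policies, see \cite{brv,tx}.

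Nov, Weiss and Zhang \cite{nwz} showed that, when service rates depend only on the server, pooling on the fluid scale is decided by the rates alone. The symmetric chain satisfies their condition for every $J$. The fluid scale does not see the \emph{server span}, which is the distance between the leading and the trailing server. They estimated the span by simulation for small systems, including chains of three and four servers, and found that it depends on the service time distribution. The span measures how far FCFS is from serving customers in their global order of arrival. {\it How does it grow with $J$ when there is no product form, and at what load does a chain begin to behave like a pooled system?}

For constant service times the first question is also a well known problem on balanced allocations. Balls arrive at uniformly chosen edges of a graph, and each is placed at the less loaded endpoint \cite{kp,ptw}. The span is then the gap between the largest and the smallest load. On the cycle, Peres, Talwar and Wieder \cite{ptw} bounded the gap by $O(J\log J)$. Simulations point to $\sqrt J$ \cite{ans,bf}. Better upper bounds are known for other processes, in which the two endpoints also average their loads \cite{ans}, or the choice uses global information \cite{bf,ok2}. Lower bounds at the scale $\sqrt J$ are, to our knowledge, due to Okechukwu \cite{ok1}. We know of no earlier upper bound of the form $J^{1-\delta}$ for the greedy process itself.

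We prove the following for the chain with constant service times.
\begin{itemize}
\item Neighbouring servers stay within $(\log J)^C$ of each other (Theorem \ref{thm.neighbours}).
\item The span at time $t$ is of order $\min\{t^{1/4},\sqrt J\}$, up to a factor $(\log J)^C$. In steady state its mean lies between $c\sqrt J$ and $\sqrt J(\log J)^C$ (Theorem \ref{thm.span}).
\item In the slotted queue with load $\rho$ close to 1, the mean waiting time is of order $(1-\rho)^{-1/3}+1/(J(1-\rho))$, up to a factor $(\log J)^C$ in the first term (Theorem \ref{thm.wait}).
\end{itemize}

The proof follows the effect of one additional customer, which spreads along the chain by repeated averaging. To our knowledge this representation is also due to Okechukwu \cite{ok1}, and we reprove what we need of it. A lower bound on the span requires that the effect spreads no faster than a diffusion. An upper bound requires that it spreads no slower, and this could fail if neighbouring servers drifted far apart. Our main step is to rule this out, by a pathwise comparison with a sequence of younger and steeper systems. The comparison is a discrete relative of Sturm's principle on sign changes \cite{ang}, and its use across scales resembles sprinkling for conservative particle systems \cite{bt}. We then apply the method of Nash \cite{nash}.

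Section \ref{sec.model} defines the model and gives a rough bound on the span. Section \ref{sec.one} treats the additional customer, and Section \ref{sec.tilt} the comparison systems. The three theorems are proved in Sections \ref{sec.neigh}, \ref{sec.span} and \ref{sec.wait}. Section \ref{sec.other} discusses other service time distributions.

\section{The stochastic system model}
\label{sec.model}

Until Section \ref{sec.wait} the system is overloaded. An infinite sequence of customers is present from the start, with independent uniform types. All servers start together, and every service lasts one unit. When two servers want the same customer at the same instant, a fair coin attached to the customer decides between them.

Reveal the customers one at a time. Let $x_j$ be the number of revealed customers that are served by $s_j$. This is also the time at which $s_j$ is finished with them. Under FCFS, a newly revealed customer of type $c_j$ is served by whichever of $s_j,s_{j+1}$ has the smaller value of $x$. The \emph{span} is
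\[
\Gamma(x)=\max_j x_j-\min_j x_j .
\]
It is the time between the moments at which the first and the last server pass a given place in the queue. In \cite{nwz} the span is counted in customers. While $\Gamma\le g$, the $k$th customer of every server has an index within $Jg$ of $Jk$, so that count is at most $2Jg$.

We reveal customers at the points of a Poisson process of rate $J$. From now on, time refers to this clock, and $\Gamma(t)=\Gamma(x(t))$.

We shall need tilted versions of this process. For an integer $p\ge0$, a state of \emph{slope} $p$ is a sequence $x\in\Z^{\Z}$ with $x_{j+J}=x_j+pJ$. The chain itself has slope 0. Edge $j$ joins sites $j$ and $j+1$, and $h_j=x_{j+1}-x_j$. A \emph{mark} is a pair $\omega=(j,\lt)$ or $\omega=(j,\rt)$, which records a type and a coin. It \emph{selects} the site
\[
\kappa(x,\omega)=
\begin{cases}
j, & \text{if } h_j>0, \text{ or } h_j=0 \text{ and } \omega=(j,\lt),\\
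j+1, & \text{otherwise.}
\end{cases}
\]
The $2J$ marks of one period \emph{ring} independently at rate $1/2$, and each rings together with its translates by multiples of $J$. A ring that selects $k$ changes $x$ to $x+e_k$, where $e_k$ is the indicator of $k+J\Z$. We write $\F_t$ for the history of the rings and $\LL$ for the generator. All processes in the paper are driven by the same rings. Sums over sites, edges or marks run over one period unless stated otherwise.

The rule has the following property.
\begin{quote}
(M) A mark that selects $k$ still selects $k$ after other sites are raised.
\end{quote}
It follows that the coordinatewise order between two states of equal slope is preserved by every ring.

Let $A_j(t)$ count the rings of edge $j$ up to time $t$, and let the \emph{flux} $F_j(t)$ count those that selected $j+1$. Then
\begin{equation}\label{eq.balance}
x_j(t)=x_j(0)+A_j(t)-F_j(t)+F_{j-1}(t).
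\end{equation}
The flux $F_j$ increases at rate $d_j$, and site $j$ is selected at rate $R_j$, where
\[
d_j=\I\{h_j<0\}+\tfrac12\I\{h_j=0\},\qquad R_j=1-d_j+d_{j-1}\in[0,2].
\]
Put $\tx_j=x_j-pj-J^{-1}\sum_i(x_i-pi)$. A state is \emph{flat} if $\tx=0$.

Throughout, $J$ is sufficiently large, $z=\log J$, and $c,C$ are positive absolute constants that may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $r$, its complement has probability at most $J^{-r}$ for all $J\ge J_0(r)$, uniformly in the other parameters. This property is preserved by intersecting polynomially many events. A Poisson variable of mean $m$ is w.o.p.\ within $z\sqrt m+z^2$ of its mean. In particular, an edge rings w.o.p.\ at most $2z^2$ times in a unit interval. We use this to pass from integer times to all times.

The first lemma turns bounds on local averages of $\tx$ into bounds on $\tx$. It uses an exponential potential, as in \cite{ptw}.

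\begin{lemma}\label{lem.pot}
Let $1\le\ell\le J$, $\theta=1/(24(p+1)\ell)$ and $\Psi(x)=\sum_j(e^{\theta\tx_j}+e^{-\theta\tx_j})$. Suppose that $x$ has slope $p$, and that the average of $\tx$ over every $\ell$ consecutive sites lies in $[-a,a]$. Then
\[
\LL\Psi(x)\le\frac\theta\ell\Big(Je^{\theta a}-\frac{\Psi(x)}8\Big).
\]
\end{lemma}

\begin{proof}
Put $w_j=e^{\theta\tx_j}$ and $\Psi_+=\sum_jw_j$. A ring that selects $k$ changes $\tx$ by $e_k-1/J$. Since $e^y\le1+y+y^2$ for $|y|\le1$, summation by parts gives
\[
\LL\Psi_+\le\theta\sum_jw_j(R_j-1)+3\theta^2\Psi_+=-\theta D+3\theta^2\Psi_+,\qquad D=\sum_jd_j(w_j-w_{j+1}).
\]
Considering the cases $h_j\le0$ and $h_j>0$ separately, we find
\[
w_j-w_{j+1}\le2d_j(w_j-w_{j+1})+\theta pw_j ,
\]
and the right side is nonnegative. For each $i$, some $i'\in[i,i+\ell-1]$ has $w_{i'}\le e^{\theta a}$. Telescoping from $i$ to $i'$ and summing over $i$ gives $\Psi_+\le Je^{\theta a}+\ell(2D+\theta p\Psi_+)$. Hence $2\ell D\ge\Psi_+/2-Je^{\theta a}$. Since $3\theta\ell\le1/8$, we obtain
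\[
\LL\Psi_+\le\frac\theta\ell\Big(\frac{Je^{\theta a}}2-\frac{\Psi_+}8\Big).
\]
For $w_j=e^{-\theta\tx_j}$ the argument is the same. Take $D=\sum_jd_j(w_{j+1}-w_j)$, use $w_{j+1}-w_j\le2d_j(w_{j+1}-w_j)+\theta pw_{j+1}$, and telescope to the left.
\end{proof}

\begin{corollary}\label{cor.rough}
For slope $0$, any initial state and all $t,r\ge0$,
\[
\P\big(\|\tx(t)\|_\infty>\|\tx(0)\|_\infty+r\big)\le8Je^{-r/(24J)}.
\]
The law of $\tx(t)$ converges to a unique stationary distribution.
\end{corollary}

\begin{proof}
Lemma \ref{lem.pot} always applies with $\ell=J$ and $a=0$. It gives $\E\Psi(x(t))\le\max\{\Psi(x(0)),8J\}$, and the bound follows from Markov's inequality. A flat state can be reached from every state by repeatedly raising a lowest site. The drift inequality then gives convergence by Foster's criterion.
\end{proof}

\section{The effect of one additional customer}
\label{sec.one}

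The \emph{cell} of site $k$ in state $x$ is the set of marks that select $k$. It consists of at most two marks of edge $k-1$ and at most two of edge $k$. Suppose that the rings in $(t,T]$ occur at times $t_1<\cdots<t_r$ and select the sites $k_1,\ldots,k_r$. Let $\Pi_i$ be the operator on functions of marks that replaces the values on the cell of $k_i$ in $x(t_i-)$ by their average, and does the same on each translate of this cell. Put
\[
P_{t,T}=\Pi_1\Pi_2\cdots\Pi_r .
\]
On periodic functions, each $\Pi_i$ is an orthogonal projection for the Euclidean norm $\|\cdot\|$ over one period. It preserves the mean and does not increase $\|\cdot\|_1$ or $\|\cdot\|_\infty$.

Let $\gamma$ be a real sequence whose increments $\gamma_{j+1}-\gamma_j$ have period $J$. Put $\D(\gamma)=\sum_j(\gamma_{j+1}-\gamma_j)^2$. For a mark $\omega$ of edge $j$, put
\[
\gamma^\circ(\omega)=\gamma_j,\qquad \gamma^T(\omega)=\gamma_{\kappa(x(T),\omega)} .
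\]

\begin{lemma}\label{lem.one}
Insert an additional ring of the mark $\omega$ at time $t\le T$. Condition on $\F_t$ and on the path of the unperturbed process $x$.

{\rm(i)} If $\gamma$ is periodic, the mean change in $\sum_j\gamma_jx_j(T)$ is $P_{t,T}\gamma^T(\omega)$.

{\rm(ii)} The mean change in $\sum_j(\gamma_{j+1}-\gamma_j)F_j(T)$ is $P_{t,T}\gamma^T(\omega)-\gamma^\circ(\omega)$.

\noindent Moreover,
\begin{equation}\label{eq.slow}
\E\big[\|P_{t,T}\gamma^T-\gamma^\circ\|^2\,\big|\,\F_t\big]\le4(1+T-t)\,\D(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
We maintain a mark $\omega_s$, with $\omega_t=\omega$, such that the perturbed state at time $s$ is $x(s)+e_l$ with $l=\kappa(x(s),\omega_s)$. Let a ring $\eta$ select $k$ in $x$. If $k\not\equiv l$ modulo $J$, then by (M) the ring also selects $k$ in $x+e_l$, and $\omega_s$ still selects $l$ in $x+e_k$. In this case we keep $\omega_s$. Otherwise, choose the translate of $\eta$ that selects $l$. The new states are $x+e_l$ and $x+e_l+e_{\kappa(x+e_l,\eta)}$, and we replace $\omega_s$ by $\eta$.

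Given the path of $x$, the marks of the rings are independent and uniform on the cells of the selected sites. So $\omega_s$ is a Markov chain with transition operators $\Pi_1,\ldots,\Pi_r$. This gives (i).

A ring of edge $j$ that selects $k$ contributes $\gamma_k-\gamma_j$ to the sum in (ii). The differences between the contributions in the two processes telescope to $\gamma^T(\omega_T)-\gamma^\circ(\omega)$. This gives (ii).

For \eqref{eq.slow}, put $v_i=\Pi_i\cdots\Pi_r\gamma^\circ-\gamma^\circ$ and $v_{r+1}=0$. These functions are periodic, and
\[
v_i=\Pi_iv_{i+1}+(\Pi_i\gamma^\circ-\gamma^\circ).
\]
The first term is constant on the cell of $k_i$. The second is supported on that cell and has sum zero. They are therefore orthogonal, and
\[
\|v_i\|^2\le\|v_{i+1}\|^2+(\gamma_{k_i}-\gamma_{k_i-1})^2 .
\]
Since $R_k\le2$, we get $\E[\|v_1\|^2|\F_t]\le2(T-t)\D(\gamma)$. Finally, $\|P_{t,T}(\gamma^T-\gamma^\circ)\|^2\le\|\gamma^T-\gamma^\circ\|^2\le2\D(\gamma)$.
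\end{proof}

Let $X$ be either of the sums in Lemma \ref{lem.one}. Let $u_t(\omega)$ be the conditional expectation, given $\F_t$, of the corresponding mean change. By the Markov property, $M_t=\E[X|\F_t]$ is a compensated jump martingale that jumps by $u_{t-}(\omega)$ when $\omega$ rings. Hence
\[
\langle M\rangle_T=\tfrac12\int_0^T\|u_t\|^2\,dt .
\]
We use Freedman's inequality in continuous time \cite{dz}. If the jumps are bounded by $b$, then $\P(|M_T-M_0|\ge r,\ \langle M\rangle_T\le v)\le2\exp(-r^2/(2v+2br/3))$. Consequently,
\begin{equation}\label{eq.freedman}
\text{if } |u|\le b \text{ and } \langle M\rangle_T\le v \text{ w.o.p., then } |X-\E X|\le z\sqrt v+z^2b \text{ w.o.p.}
\end{equation}

\section{Tilted systems}
\label{sec.tilt}

We show that a system started flat with slope $p$ has flux rate of order $1/(p+1)$, and that its fluctuations at time $T$ are much smaller than $\sqrt T$. Fix $K=30000$. We make no attempt to optimize exponents.

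\begin{lemma}\label{lem.tilt}
Let $x(0)$ be flat with slope $p\le z^{30}$, and let $z^K\le T\le J^{2.1}$. Then the following hold w.o.p.

{\rm(i)} For all $j$, $F_j(T)\ge\dfrac T{20(p+1)}-T^{0.81}$. If $p\ge1$, also $F_j(T)\le\dfrac T{2p}+T^{0.81}$.

{\rm(ii)} For all $t\le T$, $\|\tx(t)\|_\infty\le T^{0.42}$.
\end{lemma}

\begin{proof}
We may take $x_j(0)=pj$. Note that $z,p\le T^{0.001}$. The law of $(x_j(t)-pj)_j$ is invariant under translations, so $\E h_j(t)=p$, and $\varphi(t)=\E F_j(t)$ does not depend on $j$.

\emph{The mean flux.} By translation invariance,
\begin{align*}
\frac d{dt}\E(x_0-t)^2&=\E R_0+2\E[(x_0-t)(d_{-1}-d_0)]\\
&=1+2\E[d_0(h_0-p)]=1-2\E h_0^--2p\,\E d_0 .
\end{align*}
Integration gives $2p\varphi(T)+2\int_0^T\E h_0^-\,dt\le T$. Thus $2p\varphi(T)\le T$, and the time average of $\E h_0^+$ over $[0,T]$ is at most $p+\frac12$.

For a lower bound, put $q=p+1$ and $\psi=e^{-h_0^+/q}$. When $h_0\ge1$, it increases at rate $R_1\le1$ and decreases at rate $R_0\ge1$, so $\LL\psi\ge\psi/q^2$. When $h_0\le0$, we have $\LL\psi\ge-2/q$ and $d_0\ge\frac12$. In both cases
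\[
\LL\psi\ge\psi/q^2-6d_0/q .
\]
Jensen's inequality gives $\int_0^T\E\psi\,dt\ge T/e$. Therefore $1\ge T/(eq^2)-6\varphi(T)/q$. Since $T\ge30q^2$, it follows that $\varphi(T)\ge T/(20q)$.

\emph{Fluctuations of the flux.} Let $\ell=\lceil T^{0.4}\rceil\le J$. For $\gamma_j=\lceil j/J\rceil$, the sum in Lemma \ref{lem.one}(ii) is $F_0$. Write $\gamma=\gamma'+\gamma''$, where $\gamma'_j=\min\{j/\ell,1\}$ for $0\le j\le J$, and $\gamma''$ is periodic. Then $\D(\gamma')=1/\ell$. The sequence $\gamma''$ takes values in $[0,1]$ and is supported on fewer than $\ell$ sites of a period. Apply \eqref{eq.slow} to $\gamma'$, and the contraction property of $P$ to $\gamma''$. For any terminal time up to $T$, this gives
\[
\|u_s\|\le2\sqrt{(1+T)/\ell}+C\sqrt\ell\le CT^{0.3}.
\]
Now use \eqref{eq.freedman} with $b=CT^{0.3}$ and $v=CT^{1.6}$. We obtain, w.o.p.,
\begin{equation}\label{eq.flux}
|F_j(t)-\varphi(t)|\le T^{0.81}\qquad\text{for all } j \text{ and all } t\le T.
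\end{equation}
This proves (i).

\emph{Fluctuations of the state.} By \eqref{eq.balance}, \eqref{eq.flux} and Poisson concentration, w.o.p.\ every average of $\tx(t)$ over $\ell$ consecutive sites, for every $t\le T$, is at most
\[
2T^{0.81}/\ell+Cz\sqrt{T/\ell}\le3T^{0.41}=:a
\]
in absolute value. Until this first fails, Lemma \ref{lem.pot} shows that $\Psi(x(t))+(T-t)Je^{\theta a}$ is a nonnegative supermartingale. The maximal inequality gives, w.o.p.,
\[
\sup_{t\le T}\|\tx(t)\|_\infty\le a+z^2/\theta\le T^{0.42}. \qedhere
\]
\end{proof}

\section{The distance between neighbouring servers}
\label{sec.neigh}

The next lemma is deterministic. It says that, once a system has carried enough more flux than a steeper flat system, its increments are dominated by those of the steeper one.

\begin{lemma}\label{lem.sturm}
Let $x(0)$ have slope $p$, with $\|\tx(0)\|_\infty\le H$ and $H\ge1$. Let $x'(0)$ be flat with slope $p'\ge p+1$, and use primes for the quantities of $x'$. Then for all $j$ and $t$:

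{\rm(i)} $F_j(t)\ge F'_j(t)-6H^2$.

{\rm(ii)} If $F_j(t)>F'_j(t)+6H^2$, then $h_j(t)\le h'_j(t)+1$.
\end{lemma}

\begin{proof}
Put $y=x-x'$ and fix an integer $m$. Choose integers $V_i(0)$, $i\in\Z$, with $V_i(0)-V_{i-1}(0)=y_i(0)-m$, and set
\[
V_i(t)=V_i(0)-F_i(t)+F'_i(t).
\]
By \eqref{eq.balance}, $V_i-V_{i-1}=y_i-m$ at all times. Hence $V_{i+1}-2V_i+V_{i-1}=h_i-h'_i$.

The value $V_i$ increases only when a ring of edge $i$ selects $i$ in $x$ and $i+1$ in $x'$. This requires $h_i>h'_i$. So when $V_i$ increases, one of its two neighbours is already at least as large as the new value. In the same way, when $V_i$ decreases, one of its neighbours is already at most the new value. In particular, $\sup_iV_i$ never increases.

Call $i<k<l$ a \emph{valley} if $V_i>V_k<V_l$, and call $V_k$ its \emph{level}. We claim that a valley of level $v$ just after a ring implies a valley of level at most $v$ just before it. If $V_i$ has just increased, replace $i$ by a neighbour that is at least as large. Do the same for $l$. If $V_k$ has just decreased, replace $k$ by a neighbour that is at most $v$. Before the ring, the two outer indices so obtained had values above $v$, and the middle one had value at most $v$. Each index moved by at most one, and two indices that both moved were at least $J$ apart. Their order is therefore preserved, which proves the claim.

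At time 0 there is a real number $\xi$ such that
\[
V_i-V_{i-1}=(p'-p)(\xi-i)+\tx_i .
\]
Put $r=H/(p'-p)\le H$. This increment is positive for $i<\xi-r$, negative for $i>\xi+r$, and at most $2H$ in absolute value in between. Call $k$ \emph{central} if $\xi-r-1\le k\le\xi+r$. The maximum of $V(0)$ is attained at a central index. The middle index of every valley of $V(0)$ is central, and so is every $k$ with $V_k(0)=V_{k-1}(0)$. For central $k$,
\begin{equation}\label{eq.central}
V_k(0)\ge\sup_iV_i(0)-2H(2H+1)\ge\sup_iV_i(0)-6H^2 .
\end{equation}

For (i), take $m=y_j(0)$. Then $j$ is central, and $V_j(t)\le\sup_iV_i(0)\le V_j(0)+6H^2$.

For (ii), suppose that $h_j(t)\ge h'_j(t)+2$, and take $m=y_j(t)+1$. Then $j-1<j<j+1$ is a valley at time $t$. By the claim, there is a valley of level at most $V_j(t)$ at time 0. By \eqref{eq.central}, $V_j(t)\ge V_j(0)-6H^2$, that is, $F_j(t)\le F'_j(t)+6H^2$.
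\end{proof}

\begin{theorem}\label{thm.neighbours}
Let $L=z^{3K}$ and consider the chain, which has slope $0$. Suppose that either $x(0)$ is flat and $t\ge0$, or $\Gamma(0)\le Jz^3$ and $t\ge J^2z^7$. Then w.o.p.
\[
|h_j(s)|\le L\qquad\text{for all } j \text{ and all } s\in[t,t+J^3].
\]
\end{theorem}

\begin{proof}
We first isolate one step of the argument. Let a process $x$ of slope $p$ satisfy $\|\tx(t-T)\|_\infty\le H$ w.o.p. Suppose that
\begin{equation}\label{eq.step}
p':=20(p+2)\le z^{30},\qquad z^K\le T\le J^{2.1},\qquad 1\le H^2\le\frac T{1000(p+2)} .
\end{equation}
Start two flat systems at time $t-T$, one with slope $p+1$ and one, $x'$, with slope $p'$. Count all fluxes over $(t-T,t]$. Compare $x$ with the first system by Lemma \ref{lem.sturm}(i), and apply Lemma \ref{lem.tilt}(i) to both flat systems. This gives, w.o.p.\ for all $j$,
\[
F_j-F'_j\ge\frac T{20(p+2)}-\frac T{40(p+2)}-2T^{0.81}-6H^2>6H^2 .
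\]
By Lemma \ref{lem.sturm}(ii), w.o.p.
\begin{equation}\label{eq.dom}
h_j(t)\le h'_j(t)+1\qquad\text{for all } j.
\end{equation}

We now construct systems $x^{(0)},x^{(1)},\ldots$, where $x^{(i)}$ starts flat at time $t-T_i$ with slope $p_i$. If $t\ge J^2z^7$, take $T_0=J^2z^7$ and $p_0=40$. By Corollary \ref{cor.rough}, the step applies to $x$ with $H=2Jz^3$, so $h(t)\le h^{(0)}(t)+1$ w.o.p. If $t<J^2z^7$, then $x(0)$ is flat, and we take $x^{(0)}=x$, $T_0=t$ and $p_0=0$.

Put $T_{i+1}=T_i^{0.9}$ and $p_{i+1}=20(p_i+2)$. Let $n$ be the first index with $T_{n+1}<z^K$. Since $T_0\le e^{3z}$, we have $n\le\log(3z)/\log(10/9)$. Hence, for $i\le n$,
\[
p_i\le40\cdot21^n\le40(3z)^{29}\le z^{30}.
\]
For $i<n$, Lemma \ref{lem.tilt}(ii) gives $\|\tx^{(i)}(t-T_{i+1})\|_\infty\le T_i^{0.42}$ w.o.p. Since $T_i^{0.84}\le T_i^{0.9}/(1000(p_i+2))$, condition \eqref{eq.step} holds with $T=T_{i+1}$. So \eqref{eq.dom} gives $h^{(i)}(t)\le h^{(i+1)}(t)+1$ w.o.p.

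The last system has age $T_n<z^{K/0.9}$. Its increment $h^{(n)}_j(t)$ is at most $p_n$ plus the number of rings of edges $j$ and $j+1$ during that time. Altogether, w.o.p.
\[
h_j(t)\le h^{(n)}_j(t)+n+1\le z^{2K}.
\]
Reflecting the chain and exchanging left with right gives the same bound for $-h_j(t)$. Apply these bounds at the times $t,t+1,\ldots,t+J^3$.
\end{proof}

\section{The server span}
\label{sec.span}

From now on the slope is 0. Put
\[
\Lambda=L^2z^3,\qquad T_*=\Lambda^2J^2z^3 .
\]
Thus $\Lambda$ is a fixed power of $z$, and $4J^2z^7\le T_*\le J^3$. Fix two sites $i$ and $i'$, and let $\gamma=e_i-e_{i'}$. Let $m$ be the mean of $\gamma^T$ over the $2J$ marks. Since cells have at most four marks, $\|\gamma^T\|_1\le8$ and $|m|\le4/J$.

\begin{lemma}\label{lem.nash}
Suppose that either $x(0)$ is flat and $T\le T_*$, or $\Gamma(0)\le Jz^3$ and $T_*/2\le T\le T_*$. Then w.o.p., for all $t\in[0,T)$,
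\[
\|P_{t,T}\gamma^T-m\|^2\le C\min\Big\{\frac\Lambda{\sqrt{T-t}},\ \exp\Big(-\frac{c(T-t)}{\Lambda^2J^2}\Big)\Big\}.
\]
\end{lemma}

\begin{proof}
Let $S=0$ in the first case and $S=J^2z^7$ in the second. Further projections do not increase the left side, and $T-S\ge T/2$. It is therefore enough to treat $t\ge S$. Cut $[S,T]$ into windows of length $\Lambda$, starting from $T$. We claim that w.o.p.\ every complete window has the following properties.
\begin{itemize}
\item[(a)] Each site is selected at some moment when it is not above either neighbour.
\item[(b)] Each edge $j$ rings at some moment when $h_j\ne0$.
\item[(c)] Each edge rings at most $2\Lambda$ times.
\end{itemize}
Property (c) is a Poisson estimate. In each unit interval, with probability at least $c$, edge $j$ rings twice while the adjacent edges do not ring. One of these two rings finds $h_j\ne0$, and (b) follows.

For (a), let $\zeta=(x_k-x_{k-1})^++(x_k-x_{k+1})^+$, and suppose that $\zeta>0$. A strictly lower neighbour is selected at rate at least 1, and this decreases $\zeta$ by 1. If the other neighbour is higher than $x_k$, then $\zeta$ increases by 1 at rate 1. If it is equal to $x_k$, then $\zeta$ increases by 2 at rate $\frac12$. If it is lower, then $\zeta$ cannot increase. Thus $\LL\zeta\le0$, and
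\[
\LL(2L+2-\zeta)^2\ge1\qquad\text{when } 0<\zeta\le2L .
\]
The mean time until $\zeta=0$ or $\zeta>2L$ is therefore at most $(2L+2)^2$. Once $\zeta=0$, it stays 0 until $k$ is selected, which happens at rate at least 1. So from any state, with probability at least $\frac12$, within time $CL^2$ either the event in (a) occurs at $k$ or some $|h_j|$ exceeds $L$. A window contains $cz^3$ such trials, and Theorem \ref{thm.neighbours} excludes the second possibility. This proves (a).

Arrange the marks on a cycle in the order
\[
\ldots,\ (j,\lt),\ (j,\rt),\ (j+1,\lt),\ \ldots
\]
Let $\D(w)$ be the sum of the squared differences of a function $w$ over adjacent marks. By (a) and (b), any two adjacent marks are averaged together at least once in each window. By (c), each mark takes part in at most $6\Lambda$ averagings in a window.

Let the projections of one window carry $w$ to $w'$, with successive changes $\Delta_1,\Delta_2,\ldots$. By orthogonality, $\sum_n\|\Delta_n\|^2=\|w\|^2-\|w'\|^2$. Adjacent marks $\omega,\omega'$ have equal values at some stage, so
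\[
|w(\omega)-w(\omega')|\le\sum_n\big(|\Delta_n(\omega)|+|\Delta_n(\omega')|\big).
\]
At most $12\Lambda$ of these terms are nonzero. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq.dissip}
\D(w)\le24\Lambda\big(\|w\|^2-\|w'\|^2\big).
\end{equation}

Let $w$ have mean zero. The total variation of $w|w|$ around the cycle is at least $\|w\|_\infty^2$ and at most $2\|w\|\D(w)^{1/2}$. Combining this with $\|w\|^2\le\|w\|_1\|w\|_\infty$, and with $\|w\|^2\le2J\|w\|_\infty^2$, we get
\begin{equation}\label{eq.nash}
\|w\|^6\le4\|w\|_1^4\,\D(w),\qquad\|w\|^2\le16J^2\D(w).
\end{equation}
Take $w_r=P_{T-r\Lambda,T}\gamma^T-m$ and $a_r=\|w_r\|^2$. Then $w_r$ has mean zero and $\|w_r\|_1\le16$. By \eqref{eq.dissip} and \eqref{eq.nash},
\[
a_r-a_{r+1}\ge\frac c\Lambda\max\{a_r^3,\ a_r/J^2\}.
\]
The first bound gives $a_{r+1}^{-2}\ge a_r^{-2}+c/\Lambda$, so $a_r\le C\sqrt{\Lambda/(r+1)}$. The second gives $a_r\le Ce^{-cr/(\Lambda J^2)}$. Take $r=\lfloor(T-t)/\Lambda\rfloor$.
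\end{proof}

Next we show that an initial imbalance is forgotten by time $T_*$.

\begin{lemma}\label{lem.forget}
If $\Gamma(0)\le Jz^3$, then $|\E[x_i(T_*)-x_{i'}(T_*)]|\le1$.
\end{lemma}

\begin{proof}
Let $f(x,T)$ be the mean of $x_i(T)-x_{i'}(T)$ for the initial state $x$. Let $\Gamma(x)\le Jz^3$ and $T\in[T_*/2,T_*]$. By Lemmas \ref{lem.one}(i) and \ref{lem.nash}, for every mark $\omega$,
\[
f(x+e_{\kappa(x,\omega)},T)-f(x,T)=\E P_{0,T}\gamma^T(\omega)=\E m+O(J^{-10}).
\]
By the backward equation, $\partial_Tf(x,T)$ is half the sum of the left side over the $2J$ marks. A lowest site $k$ of $x$ is selected by $(k,\lt)$. For such $k$, therefore,
\[
f(x,T)+J^{-1}\partial_Tf(x,T)=f(x+e_k,T)+O(J^{-10}).
\]
Solve this linear equation on $[T-1,T]$, and use $|f|\le Jz^3+2T_*\le3J^3$. For $T\ge T_*/2+1$ we obtain
\[
|f(x,T)|\le\sup_{T-1\le s\le T}|f(x+e_k,s)|+CJ^{-10}.
\]
Repeatedly raising a lowest site leads from $x$ to a flat state in at most $J^2z^3\le T_*/2$ steps, without increasing the span. At a flat state $f=0$ by symmetry. Hence $|f(x,T_*)|\le Cz^3J^{-8}$.
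\end{proof}

\begin{theorem}\label{thm.span}
Let the chain start flat.

{\rm(i)} For every $t\ge0$, both w.o.p.\ and in expectation,
\[
\Gamma(t)\le(\log J)^C\min\{(1+t)^{1/4},\sqrt J\}.
\]

{\rm(ii)} For every $t\ge1$, both $\E\Gamma(t)$ and $\E|x_0(t)-x_0(0)-t|$ are at least $c\min\{t^{1/4},\sqrt J\}$.

{\rm(iii)} In steady state, $\Gamma\le\sqrt J(\log J)^C$ w.o.p., and
\[
c\sqrt J\le\E\Gamma\le\sqrt J(\log J)^C .
\]
\end{theorem}

\begin{proof}
(i) Consider either situation of Lemma \ref{lem.nash}, and let $G$ be the event in that lemma. By Doob's inequality, w.o.p.\ $\P(G^c|\F_s)\le1/J$ for all $s\le T$. Let $X=x_i(T)-x_{i'}(T)$. We always have $|u_s|\le1$ and $\|P_{s,T}\gamma^T\|^2\le8$, and
\[
\|P_{s,T}\gamma^T\|^2=\|P_{s,T}\gamma^T-m\|^2+2Jm^2 .
\]
By Jensen's inequality, w.o.p.\ $\|u_s\|^2\le C\Lambda(T-s)^{-1/2}+C/J$ for all $s<T$. Since $T\le T_*$, it follows that w.o.p.
\[
\langle M\rangle_T\le C\big(\Lambda\sqrt T+T/J\big)\le C\Lambda z^2\sqrt T .
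\]
By \eqref{eq.freedman}, $|X-\E X|\le z^C(1+T)^{1/4}$ w.o.p.

If $t\le T_*$, take $T=t$, and note that $\E X=0$. If $t>T_*$, Corollary \ref{cor.rough} gives $\Gamma(t-T_*)\le Jz^3$ w.o.p. Condition on the state at that time, take $T=T_*$, and use Lemma \ref{lem.forget} to bound the conditional mean of $X$. In both cases, a union bound over $i,i'$ gives the statement w.o.p. By Corollary \ref{cor.rough}, $\E\Gamma(t)^4\le C(Jz)^4$. So the exceptional event contributes negligibly to the first two moments.

(ii) Take $x(0)=0$. Put $s=\min\{t,J^2/2000\}$ and $\ell=\lceil40\sqrt s\rceil\le J$. Let $g$ be the periodic sequence with $g_j=\sin(2\pi j/\ell)$ for $0\le j<\ell$, and $g_j=0$ on the rest of the period. Then $\sum_jg_j=0$, $\|g^\circ\|^2=\ell$ and $\D(g)\le40/\ell$.

Let $X=\sum_jg_jx_j(t)$. For $r\in[t-s,t]$, inequality \eqref{eq.slow} gives
\[
\|u_r-g^\circ\|^2\le160(1+s)/\ell\le\ell/4 .
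\]
Thus the predictable quadratic variation of $M$ over $[t-s,t]$ lies between $s\ell/8$ and $9s\ell/8$, and the jumps are bounded by 1. For $Y=X-\E[X|\F_{t-s}]$ we get $\E Y^2\ge s\ell/8$. The Burkholder--Rosenthal inequality gives $\E Y^4\le C(s\ell)^2$. By H\"older's inequality,
\[
2\,\E|X|\ge\E|Y|\ge(\E Y^2)^{3/2}(\E Y^4)^{-1/2}\ge c\sqrt{s\ell}.
\]
Since $\sum_jg_j=0$, we have $\E|X|\le\ell\,\E\Gamma(t)$ and $\E|X|\le\ell\,\E|x_0(t)-t|$. Both expectations are therefore at least $c\sqrt{s/\ell}\ge cs^{1/4}$.

(iii) Let $t\to\infty$. Corollary \ref{cor.rough} gives convergence in law and uniform integrability.
\end{proof}

\begin{remark}
For balanced allocations one usually fixes the number $n$ of balls. The bound $\Gamma\le\sqrt J(\log J)^C$ holds w.o.p.\ after exactly $n$ customers, for every $n$. If $n\le JT_*$, condition on exactly $n$ rings by time $n/J$, an event of probability at least $cJ^{-2}$. For larger $n$, note that the tail bound of Corollary \ref{cor.rough} holds for the jump chain, with the same proof. So the span is w.o.p.\ at most $Jz^3$ after $n-\lfloor JT_*\rfloor$ customers. From that state, apply the proof of (i) with $T=T_*$, and condition on exactly $\lfloor JT_*\rfloor$ rings.
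\end{remark}

\section{Waiting times in heavy traffic}
\label{sec.wait}

We now consider the stable chain. Customers of each type arrive in independent Poisson streams of rate $\rho=1-\varepsilon$. Services last one unit and start at integer times. The policy is FCFS, with ties between servers decided by coins as before.

Let $b_j$ be the number of waiting customers who will be served by $s_j$. An arrival of type $c_j$ is added to the smaller of $b_j$ and $b_{j+1}$. At each integer time, $b_j$ is replaced by $(b_j-1)^+$. Let $Q_j(k)$ be its value just after time $k$. Between consecutive integer times, $b$ evolves as the process $x$ run for time $\rho$. Let $W$ be the stationary waiting time.

\begin{theorem}\label{thm.wait}
There is an absolute constant $\varepsilon_0>0$ such that, for all $0<\varepsilon\le\varepsilon_0$, the system is stable and
\[
c\Big(\varepsilon^{-1/3}+\frac1{J\varepsilon}\Big)\le\E W\le(\log J)^C\varepsilon^{-1/3}+\frac C{J\varepsilon}.
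\]
\end{theorem}

\begin{proof}
Let $x$ start at 0 and use the same rings as the queue. Fix an integer $N\ge2$.

\emph{Upper bound.} Put
\[
U(k)=\max_jQ_j(k),\qquad \Delta=\max_{k\le N}\max_j|x_j(\rho k)-\rho k| ,
\]
and let $a=\max\{U(0),\lceil\Delta+\varepsilon N\rceil\}$. The integer vector $x(\rho k)-k+a$ is nonnegative for $k\le N$, and it dominates $Q(k)$ at $k=0$. By (M) and induction, it dominates $Q(k)$ for all $k\le N$. Hence
\begin{equation}\label{eq.lindley}
U(N)\le\max\{U(0)+\Delta-\varepsilon N,\ 2\Delta+1\},
\end{equation}
and $\Delta$ is independent of $Q(0)$.

We claim that
\[
(\E\Delta^2)^{1/2}\le z^CN^{1/4}+C\sqrt{N/J}.
\]
The average of the coordinates of $x$ is a Poisson process of rate $J$, divided by $J$. By Doob's inequality, its deviations contribute at most $2\sqrt{N/J}$. The remaining contribution is the root mean square of $\max_{k\le N}\Gamma(\rho k)$. For $N\le J^4$ this is at most $z^CN^{1/4}$, by Theorem \ref{thm.span}(i), a union bound and Corollary \ref{cor.rough}. For $N>J^4$, Corollary \ref{cor.rough} bounds it by $CJ\log N\le C\sqrt{N/J}$. This proves the claim.

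We can therefore choose $N$ with
\[
1\le\varepsilon N\le z^C\varepsilon^{-1/3}+\frac C{J\varepsilon},\qquad(\E\Delta^2)^{1/2}\le\frac{\varepsilon N}2 .
\]
By \eqref{eq.lindley}, $U(N)^2\le(U(0)+\Delta-\varepsilon N)^2+(2\Delta+1)^2$. Thus
\[
\E[U(N)^2\,|\,Q(0)]-U(0)^2\le-\varepsilon N\,U(0)+C(\varepsilon N)^2 .
\]
The empty state can be reached from every state. So Foster's criterion gives stability, and the stationary bound $\E U\le C\varepsilon N$. By Little's law,
\begin{equation}\label{eq.little}
\E Q_0\le\rho\,\E W\le\E Q_0+\rho ,
\end{equation}
and the upper bound follows.

\emph{Lower bound.} Start the queue in steady state. By (M), $Q(N)\ge x(\rho N)-N$. Since $\E x_0(t)=t$,
\[
\E Q_0\ge\E(x_0(\rho N)-N)^+\ge\tfrac12\E|x_0(\rho N)-\rho N|-\varepsilon N .
\]
For $t\ge1$, symmetry gives $\E|x_0(t)-t|\ge\E|J^{-1}\sum_jx_j(t)-t|\ge c\sqrt{t/J}$. For $t\ge J^2$ we have $\sqrt{t/J}\ge t^{1/4}$. Together with Theorem \ref{thm.span}(ii), this yields
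\[
\E Q_0\ge c\big(N^{1/4}+\sqrt{N/J}\big)-\varepsilon N .
\]
Take $N=\lfloor\delta(\varepsilon^{-4/3}+1/(J\varepsilon^2))\rfloor$, with $\delta\le1$. The first term is at least $c\sqrt\delta\,(\varepsilon^{-1/3}+1/(J\varepsilon))$, and the second is at most $\delta(\varepsilon^{-1/3}+1/(J\varepsilon))$. Fix $\delta$ small, and then choose $\varepsilon_0\le\frac12$ so that $N\ge2$. The lower bound follows from \eqref{eq.little}.
\end{proof}

With full flexibility, the total queue would follow the recursion $Q\mapsto(Q+A-J)^+$, where $A$ is Poisson with mean $\rho J$. Its mean waiting time is of order $1+1/(J\varepsilon)$. The term $\varepsilon^{-1/3}$ is therefore the cost of using the chain under FCFS, and adding servers does not remove it. The two terms of Theorem \ref{thm.wait} are equal at $\varepsilon=J^{-3/2}$. Up to logarithmic factors, this is the load at which pooled heavy traffic behaviour begins.

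\section{Other service time distributions}
\label{sec.other}

For exponential service the span can be computed exactly. The following is a form of the product formula of \cite{aw12,aw14}, which we include for comparison. Here $x_j$ is again the time at which $s_j$ finishes with the revealed customers. A ring now raises the selected site by an exponential amount of mean 1.

\begin{proposition}
With exponential service, $(h_0,\ldots,h_{J-1})$ has a stationary density on $\{\sum_jh_j=0\}$ proportional to $\exp(-\frac12\sum_j|h_j|)$. Under this density, $\Gamma/\sqrt{8J}$ converges in law to the range of a standard Brownian bridge as $J\to\infty$.
\end{proposition}

\begin{proof}
The proposed density is $\pi(x)=\exp(\sum_j\min\{x_j,x_{j+1}\}-\sum_jx_j)$, on states modulo constants. Since $\partial_k\log\pi=R_k-1$, the flow into $x$ through jumps of site $k$ is
\begin{multline*}
\int_0^\infty R_k(x-re_k)\,\pi(x-re_k)\,e^{-r}dr\\
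=\pi(x)\int_0^\infty R_k(x-re_k)\exp\Big(-\int_0^rR_k(x-se_k)\,ds\Big)dr=\pi(x).
\end{multline*}
The total inflow is $J\pi(x)$, which equals the outflow. Under $\pi$, the increments are independent Laplace variables of variance 8, conditioned to have sum zero. The limit follows from the invariance principle for conditioned sums \cite{lig}.
\end{proof}

The distribution of the span depends on the service time distribution, as observed in \cite{nwz}. Its growth exponent is nevertheless $1/2$ for both constant and exponential service. We expect the same exponent for all light tailed service times, but we have not proved this. We also have not removed the logarithmic factors in Theorems \ref{thm.span} and \ref{thm.wait}. Lemma \ref{lem.one} has a direct analogue on any compatibility graph, whereas Lemma \ref{lem.sturm} relies on the chain being one dimensional.

\end{document}
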